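\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\Real{\mathbb{R}}
\def\Co{\mathbb{C}}
\def\E{\mathbb{E}}
\def\h{\mathfrak{h}}
\def\so{\mathfrak{so}}
\def\su{\mathfrak{su}}
\def\sp{\mathfrak{sp}}
\def\spin{\mathfrak{spin}}
\def\zr{\ltimes}
\def\ep{\varepsilon}
\def\bn{\bar\nabla}
\def\p{\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Holonomy of closed vacuum Einstein Lorentzian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
It is proved that on a closed vacuum Einstein Lorentzian manifold every foliation by totally geodesic null hypersurfaces is parallel, and that its null direction is locally spanned by a parallel vector field. Thus closed vacuum Kundt spacetimes of any dimension have special holonomy, and so do closed vacuum Einstein manifolds with non-compact isometry group. It also follows that one of the two families of special holonomy algebras of vacuum Einstein metrics never occurs on a closed manifold. Finally, a flat Lorentzian metric on a closed manifold is deformed into vacuum Einstein metrics with generic holonomy.
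\end{abstract}

\section{Introduction}

Very little is needed to reduce the holonomy of a closed Ricci-flat Riemannian manifold. By Bochner's theorem any Killing field is parallel, and by the Cheeger--Gromoll theorem any line in the universal cover splits off \cite{Besse}. Both proofs rest on the positivity of the metric.

For Lorentzian manifolds the local theory is well understood. The holonomy algebras are known \cite{BBI,Leistner,Gal06}, and Galaev \cite{Gal} determined those of {\it vacuum Einstein} manifolds, i.e.\ of solutions of
$$\Ric=0.$$
In the locally indecomposable case, in dimension $n+2$, they are the generic algebra $\so(1,n+1)$ and certain algebras $(\Real\oplus\h)\zr\Real^n$ (type 1) and $\h\zr\Real^n$ (type 2). Global results on such manifolds with special holonomy, e.g.\ \cite{AGK,LS,Sch}, start from a parallel null vector field. The aim of this paper is to derive the existence of such a field from compactness and the Einstein equation.

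Let $L$ be a Lipschitz distribution of null lines on a Lorentzian manifold $(M,g)$. We call $L^\perp$ {\it a null geodesic foliation} if through each point there passes a totally geodesic hypersurface everywhere tangent to $L^\perp$. Any parallel $L$ gives an example, but there are many others. For smooth $L$ the condition says that $L$ is geodesic and has no twist, shear or expansion, which defines the {\it Kundt spacetimes} of General Relativity \cite{CHPP}. Lipschitz examples come from dynamics: Zeghib \cite{Z} proved that a closed Lorentzian manifold with non-compact isometry group carries a null geodesic foliation. The following two theorems are proved in Section \ref{secMain}.

\medskip
{\bf Theorem \ref{thMain}.} {\it If $L^\perp$ is a null geodesic foliation on a closed vacuum Einstein Lorentzian manifold, then $L$ is locally spanned by a parallel vector field.}

\medskip
{\bf Theorem \ref{thHol}.} {\it The universal cover of a closed vacuum Einstein Lorentzian manifold $(M,g)$ has a parallel null vector field if $(M,g)$ has a non-compact isometry group, or a smooth foliation by null hypersurfaces with complete generators, or a nowhere vanishing null Killing field. The holonomy algebra of $(M,g)$ is never of type 1.}

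\medskip
In particular, generic holonomy forces the isometry group to be compact. The statement on Killing fields is the null counterpart of a theorem of Romero and S\'anchez \cite{RS} on timelike ones. We do not decide here which algebras of type 2 occur on closed manifolds; examples are given in \cite{Sch}.

Theorem \ref{thMain} assumes neither geodesic completeness, nor analyticity, nor compactness of the leaves. It fails with a negative cosmological constant: consider the weak stable foliation of a closed anti-de Sitter manifold $\Gamma\backslash{\rm PSL}(2,\Real)$. It also fails for complete non-compact manifolds: the near-horizon limit of the extremal Kerr metric \cite{BH} is a complete vacuum Kundt spacetime with generic holonomy.

The last example shows the difficulty. The Einstein equation induces on each leaf the equation of an extremal horizon \cite{KL}, which has non-trivial compact solutions, so an argument on a single leaf cannot suffice. We use an integral formula on the whole of $M$ and average its terms along the null geodesics. This splits the vector field of the horizon equation into two parts. The splitting is a measurable analogue of the one found by Dunajski and Lucietti \cite{DL} on compact horizons. The terms without a sign are removed with the help of the non-negative Bakry--\'Emery curvature of the leaves, an idea applied to horizons by Khuri, Woolgar and Wylie \cite{KWW}. What remains is a foliated form of the static case treated in \cite{CRT,KK}. Integrating a leafwise elliptic operator over a closed foliated manifold goes back to Garnett \cite{Gar}.

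In the Riemannian case, if the universal cover of a closed manifold has a parallel spinor, then the holonomy does not change under Ricci-flat deformations \cite{AKWW,Wang}. Section \ref{secEx} shows that this is false for Lorentzian manifolds, and that the foliation in Theorem \ref{thMain} can be destroyed by such a deformation.

\medskip
{\bf Theorem \ref{thEx}.} {\it There is an analytic family $g_\ep$ of vacuum Einstein Lorentzian metrics on a closed $6$-manifold such that $g_0$ is flat and $g_\ep$ has the holonomy algebra $\so(1,5)$ for all small $\ep\neq0$.}

\medskip
In Section \ref{secIso} we extend Theorem \ref{thMain} to totally Ricci-isotropic manifolds.

\section{Holonomy algebras and null geodesic foliations}\label{secPre}

Throughout, $(M,g)$ is a smooth connected Lorentzian manifold of dimension $n+2\geq3$, and closed means compact without boundary. We put $R(a,b)=[\nabla_a,\nabla_b]-\nabla_{[a,b]}$, $R(a,b,c,d)=g(R(a,b)c,d)$ and $\Ric(a,b)=\tr(c\mapsto R(c,a)b)$. An integral with no domain indicated is taken over $M$ with respect to the volume measure. We recall the local classification.

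\begin{theorem}\label{thGal}{\rm\cite{Gal}} Let $(M,g)$ be locally indecomposable and vacuum Einstein. If its holonomy algebra is not $\so(1,n+1)$, then it preserves a null line and equals $(\Real\oplus\h)\zr\Real^n$ or $\h\zr\Real^n$, where $\h\subset\so(n)$ is a Riemannian holonomy algebra. In the second case each non-trivial irreducible factor of $\h$ is one of $\so(k)$, $\su(k)$, $\sp(k)$, $G_2$, $\spin(7)$.
\end{theorem}

The invariant null line is unique, since two such lines would span a non-degenerate invariant plane. Hence it defines a parallel distribution $L$ on $M$. The algebra is of type 2 exactly when the connection on $L$ is flat.

From here to the end of the proof of Theorem \ref{thMain}, $M$ is closed and $L^\perp$ is a null geodesic foliation. The conclusion of that theorem is local, so we may pass to a double cover and fix a smooth unit timelike field $T$. Define $p\in L$ by $g(p,T)=1$ and put $q=T+\frac12p$. Then $q$ is null and $g(p,q)=1$. The bundle $S=\{p,q\}^\perp\simeq L^\perp/L$ is Euclidean, and $e_1,\dots,e_n$ denotes an orthonormal frame of it.

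{\bf Regularity.} A geodesic tangent to $L^\perp$ at one point stays in a leaf. Take a smooth curve $c(u)$ transverse to $L^\perp$ and a Lipschitz family of isomorphisms $A(u):\Real^{n+1}\to L^\perp_{c(u)}$. In local coordinates near the origin, the map $\Psi(u,s)=\exp_{c(u)}A(u)s$ differs from a linear isomorphism by a map with a small Lipschitz constant. So it is a bi-Lipschitz chart, and its {\it plaques} $u={\rm const}$ are open in the leaves. All $s$-derivatives of $\Psi$, and hence of $p$ and $q$, are Lipschitz. For almost every $u$ their first $u$-derivatives are smooth in $s$, with uniform bounds. We cover $M$ by finitely many such charts.

Call a measurable tensor field {\it tame} if it is smooth on almost every plaque and its leafwise derivatives of each order $k\geq0$ are essentially bounded. The fields $\nabla p$, $\nabla q$, the volume density in the charts and its inverse are tame. Let $H^{k,r}$ be the space of fields whose weak leafwise derivatives up to order $k$ lie in $L^r(M)$. The divergence of a field $Y$ tangent to the leaves involves only leafwise derivatives, and $\int\dv Y=0$ if $Y\in H^{1,1}$. The pointwise formulas below contain at most one $u$-derivative of $p$ and $q$, and they hold on almost every plaque.

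{\bf Basic fields.} Since the leaves are totally geodesic, $\nabla_xp\in L$ for $x\in L^\perp$. Thus
\begin{equation}\label{nablap}\nabla p=\theta\otimes p+p^\flat\otimes\tau\end{equation}
for a tame 1-form $\theta$ and a tame section $\tau$ of $S$. Our first goal is to show that $\tau=0$. From \eqref{nablap} we get
$$dp^\flat=\beta\wedge p^\flat,\qquad\beta=\theta-\tau^\flat.$$
In a chart, $p^\flat=\pm e^h du$, so $\beta=dh$ on the plaques. Hence $\beta$ is closed along the leaves. Note that $\beta(p)=\dv p$.

Along the leaves, $\nabla$ induces a connection $\bn$ on $S\simeq L^\perp/L$. By \eqref{nablap}, $g$ descends to a Riemannian metric on each local quotient $N$ of a leaf by the orbits of $p$, and $\bn$ is the pull-back of the Levi-Civita connection of $N$. A section $A$ of a tensor power of $S$ is {\it basic} if $\bn_pA=0$ weakly, i.e.\ if on almost every plaque it locally comes from $N$. We write $\bn A$ for the derivative in the directions of $S$, identify $S$ with $S^*$, and put $\dv_SY=\tr\bn Y$. A basic section of $S$ is {\it closed} if the dual 1-form is weakly closed on almost every plaque.

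{\bf Integration by parts.} Let $\pi$ be the $S$-component of $\nabla_pq$, and put $\mu=\pi+\tau$ and $\chi=\sum_ig(\nabla_{e_i}q,e_i)$. Then $\dv p=\theta(p)$, $\dv q=\chi-\theta(q)$, and for a section $Y$ of $S$,
\begin{equation}\label{divY}\dv Y=\dv_SY-g(\mu,Y).\end{equation}
Consider the tame vector field
$$Z=[p,q]+(\dv p)q-(\dv q)p=\pi-\tau-\chi p.$$
The second expression shows that $Z$ is tangent to the leaves. The first shows that $\dv Z=0$: this is an identity for smooth $p,q$, and it passes to Lipschitz fields by approximation. Define
\begin{equation}\label{D}DY=\dv_SY-2g(\tau,Y)=\dv Y+g(Y,Z).\end{equation}
For a function $f$ and a section $Y$ of $S$, both in $H^{1,1}$, we obtain
\begin{equation}\label{parts}\int Zf=0,\qquad\int DY=\int g(Y,Z).\end{equation}

\section{The curvature tensor}\label{secCurv}

We will need only the following part of the Einstein equation:
\begin{equation}\label{R}\Ric(x,\cdot)=0\quad\text{for all }x\in L^\perp.\end{equation}

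\begin{lemma}\label{lemCurv} If \eqref{R} holds, then $\tau$ is basic and
\begin{gather}
\Ric^N(x,y)=2g(\tau,x)g(\tau,y)-g(\bn_x\tau,y)-g(\bn_y\tau,x),\label{hor}\\
\int\beta(Z)+\int g(\tau,Z)=0.\label{int}
\end{gather}
Moreover, each closed basic $Y\in H^{2,2}$ satisfies
\begin{equation}\label{Boch}\int\Big(|\bn Y|^2+2g(\tau,Y)^2+g(Y,\bn DY)\Big)=0.\end{equation}
\end{lemma}

{\bf Proof.} The covariant exterior derivative of \eqref{nablap} is
$$R(\cdot,\cdot)p=d\theta\otimes p+p^\flat\wedge(\tau^\flat\otimes\tau-\nabla\tau).$$
Hence $R(q,x,y,p)=g(\bn_x\tau,y)-g(\tau,x)g(\tau,y)$ for $x,y\in L^\perp$. Since $R(p,x,y,q)=R(q,y,x,p)$, taking the trace gives
\begin{equation}\label{Ricxy}\Ric(x,y)=\Ric^N(x,y)+g(\bn_x\tau,y)+g(\bn_y\tau,x)-2g(\tau,x)g(\tau,y),\end{equation}
where $\Ric^N$ is pulled back to the leaf. This proves \eqref{hor}, and for $x=p$ it gives $\bn_p\tau=0$.

The classical formula $\int\Ric(p,q)=\int\big(\dv p\,\dv q-\tr(\nabla p\circ\nabla q)\big)$ extends to Lipschitz fields by approximation. By \eqref{nablap},
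$$\tr(\nabla p\circ\nabla q)=\theta(\nabla_pq)+g(p,\nabla_\tau q)=-\theta(p)\theta(q)+\theta(\pi-\tau).$$
So the integrand on the right is $-\theta(Z)$, and \eqref{int} follows.

Bochner's formula on $N$ together with \eqref{hor} reads
$$\tfrac12D\bn|Y|^2=|\bn Y|^2+2g(\tau,Y)^2+g(Y,\bn DY).$$
The function $|Y|^2$ is basic and belongs to $H^{2,1}$. By \eqref{parts}, the left hand side has integral $\frac12\int Z|Y|^2=0$. $\Box$

\section{Averaging along the null geodesics}\label{secAv}

Let $Q$ be the bundle of orthonormal frames of $S$, with the finite measure given by the volume of $M$ and the Haar measure. Let $\hat p$ be the horizontal lift of $p$ with respect to $\bn$. Let $E_i$ be the field whose value at a frame is the horizontal lift of its $i$-th vector. Sections of tensor powers of $S$ are equivariant functions on $Q$, and the basic ones are those invariant under the flow of $\hat p$.

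Denote by $\E$ the conditional expectation with respect to the $\sigma$-algebra of $\hat p$-invariant sets. It commutes with the action of ${\rm O}(n)$, so it acts on tensor fields as the $L^2$-orthogonal projection onto the basic ones. It does not increase $L^\infty$-norms. The flow of $\hat p$ is not assumed to preserve the measure. Put
$$\sigma=\E(\pi+\tau),\qquad w=\E(\pi-\tau).$$

\begin{lemma}\label{lemE} If $A$ is a tame section of a tensor power of $S$, then $\E A\in H^{1,\infty}$ and
\begin{equation}\label{dE}\bn\E A-\sigma\otimes\E A=\E(\bn A-\mu\otimes A).\end{equation}
The field $\sigma$ is closed.
\end{lemma}

{\bf Proof.} Over a small piece of a leaf, $Q$ is the pull-back of the frame bundle of $N$. The field $\hat p$ spans the fibres of the projection to that bundle, and the $E_i$ project to its standard horizontal fields. Therefore the flow $\Phi_t$ of $E_i$ permutes the orbits of $\hat p$ and preserves the $\sigma$-algebra of invariant sets. By \eqref{divY}, $\dv E_i=-\mu_i$, where $\mu_i$ are the components of $\mu$.

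Let $J_t$ be the Jacobian of $\Phi_t$ and let $f$ be a component of $A$. Then
$$\E\big((f\circ\Phi_t)J_t\big)=\big((\E f)\circ\Phi_t\big)\,\E J_t.$$
Indeed, both sides are invariant, and for a bounded invariant function $a$ their integrals against $a\circ\Phi_t$ both equal $\int_Qfa$. In $L^\infty$ we have $(f\circ\Phi_t)J_t=f+t(E_if-\mu_if)+O(t^2)$ and $\E J_t=1-t\sigma_i+O(t^2)$. Hence $(\E f)\circ\Phi_t$ is differentiable in $L^\infty$ at $t=0$, with derivative $\E(E_if-\mu_if)+\sigma_i\E f$. This proves the first claim.

Taking $A=\mu$ in \eqref{dE} and skew-symmetrizing, we get
$$E_i\sigma_j-E_j\sigma_i=\E(E_i\mu_j-E_j\mu_i)=-\E\dv[E_i,E_j].$$
We have $[E_i,E_j]=V+c\hat p$, where $c$ is tame and $V$ is the vertical field given by the same bracket on the frame bundle of $N$. The standard horizontal fields of $N$ preserve the Liouville measure, so $\dv V=0$. For each bounded invariant $a$ we have $\int_Qa\dv(c\hat p)=\int_Q\dv(ac\hat p)=0$, so $\E\dv(c\hat p)=0$. $\Box$

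\medskip
From now on we assume \eqref{R}. Since $\tau$ is basic,
\begin{equation}\label{split}2\tau=\sigma-w.\end{equation}

\begin{lemma}\label{lemDrift} If $\xi\in L^2$ is a closed basic section of $S$, then $\int g(\xi,Z)=0$.
\end{lemma}

{\bf Proof.} Let $\mathcal H$ be the Hilbert space of basic functions in $H^{1,2}$, and let $\ep>0$. For $f\in\mathcal H$ we have $\int g(\bn f,Z)f=\frac12\int Z(f^2)=0$. By the Lax--Milgram theorem there is therefore $f\in\mathcal H$ such that $Y=\xi+\bn f$ satisfies
\begin{equation}\label{weak}\int\Big(\ep f\psi+g(Y,\bn\psi)-g(Y,Z)\psi\Big)=0\end{equation}
for all $\psi\in\mathcal H$.

We claim that \eqref{weak} holds for every tame function $\psi$. By Lemma \ref{lemE}, $\E\psi\in\mathcal H$. Since $f$ and $Y$ are basic, we have $\int f\,\E\psi=\int f\psi$ and
\begin{align*}
\int g(Y,\bn\E\psi)&=\int\big(g(Y,\bn\psi)+g(Y,\sigma-\mu)\psi\big),\\
\int g(Y,Z)\,\E\psi&=\int g(Y,w)\psi.
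\end{align*}
By \eqref{split}, $g(Y,\sigma-\mu-w)=g(Y,\tau-\pi)=-g(Y,Z)$. Thus \eqref{weak} for $\E\psi$ is the same as \eqref{weak} for $\psi$.

In view of \eqref{D}, this means that $DY=\ep f$ weakly on almost every plaque. Since $Y$ is closed, this is an elliptic equation on $N$ for a local primitive of $Y$. Its coefficients are tame, so the interior estimates are uniform in the plaque. Integrating them in $u$ gives $Y\in H^{2,2}$. Now \eqref{Boch} yields
$$\int\big(|\bn Y|^2+2g(\tau,Y)^2\big)=-\ep\int g(Y,Y-\xi)\leq\frac\ep4\int|\xi|^2.$$
Hence $DY=\dv_SY-2g(\tau,Y)$ tends to zero in $L^2$ as $\ep\to0$. On the other hand, \eqref{parts} gives $\int DY=\int g(\xi,Z)+\int Zf=\int g(\xi,Z)$ for each $\ep$. $\Box$

\medskip
The form $\beta$ is closed along the leaves, but it is not basic unless $\dv p=0$. The next lemma overcomes this, and so makes a completeness assumption unnecessary.

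\begin{lemma}\label{lemBeta} We have $\int\beta(Z)=0$.
\end{lemma}

{\bf Proof.} All forms in this proof are restricted to the leaves. Let $\varphi_t$ be the flow of $p$, and let $J_t=\exp\int_0^t\beta(p)\circ\varphi_r\,dr$ be its Jacobian. A dot denotes $d/dt$. Since $d\beta=0$, Cartan's formula gives
$$dJ_t+J_t\beta=J_t\varphi_t^*\beta.$$
For a unit vector $x\in S$ write $d\varphi_t(x)=x_t+b_tp$ with $x_t\in S$. Then $|x_t|=1$ and $\dot b_t=(\mathcal L_pq^\flat)(x_t)$. So $|\dot b_t|\leq C$ and $|b_t|\leq C|t|$ with a uniform constant $C$. Also $J_t(\varphi_t^*\beta)(x)=J_t\beta(x_t)+b_t\dot J_t$.

For a compactly supported Lipschitz function $a(t)$ put $\rho=\int_\Real aJ_t\,dt$. Integration by parts in $t$ gives
\begin{align*}
(d\rho+\rho\beta)(x)&=\int_\Real\big(a\,(\beta(x_t)-\dot b_t)-\dot a\,b_t\big)J_t\,dt,\\
(d\rho+\rho\beta)(p)&=-\int_\Real\dot a\,J_t\,dt.
\end{align*}
Now take $a(t)=(k^2+t^2)^{-1}$ with $k\geq1$. It satisfies $|t\dot a|\leq2a$ and $|\dot a|\leq a/k$. Since $\int J_t$ is the volume of $M$, the function $aJ_t$ is integrable on $\Real\times M$. Approximate $a$ by $\max(a-\delta,0)$ and let $\delta\to0$. By dominated convergence, $\rho\in H^{1,1}$ and both formulas remain true. Clearly $\rho$ has a positive lower bound.

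It follows that the forms $\xi_k=\beta+d\log\rho$ are weakly closed, are bounded uniformly in $k$, and satisfy $|\xi_k(p)|\leq1/k$. By \eqref{parts}, $\int\xi_k(Z)=\int\beta(Z)$. A subsequence converges weak-$*$ in $L^\infty$ as $k\to\infty$. Its limit $\xi$ is weakly closed and annihilates $p$, hence it is basic. By Lemma \ref{lemDrift}, $\int\beta(Z)=\int\xi(Z)=0$. $\Box$

\section{Applications to closed vacuum Einstein manifolds}\label{secMain}

\begin{theorem}\label{thMain} Let $(M,g)$ be a closed vacuum Einstein Lorentzian manifold with a null geodesic foliation $L^\perp$. Then $L$ is smooth and parallel, and the induced connection on $L$ is flat. Thus $L$ is locally spanned by a parallel null vector field.
\end{theorem}

{\bf Proof.} {\it Step 1: $L$ is parallel.} By \eqref{int} and Lemma \ref{lemBeta}, $\int g(\tau,Z)=0$. By Lemmas \ref{lemE} and \ref{lemDrift}, $\int g(\sigma,Z)=0$. Using \eqref{split} we conclude that
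$$\int|w|^2=\int g(w,Z)=0.$$
So $w=0$, and $\tau=\frac12\sigma$ is closed. Moreover, \eqref{parts} becomes
\begin{equation}\label{D0}\int DY=0\quad\text{for all basic }Y\in H^{1,1}.\end{equation}

We now compute on $N$, following \cite{KK}. Equation \eqref{hor} reads $\Ric^N=2\tau\otimes\tau-2\bn\tau$. Insert it into the contracted Bianchi identity and use $\dv_S\bn\tau=\bn\dv_S\tau+\Ric^N(\tau)$. This gives
$$\bn\dv_S\tau=2(\dv_S\tau)\tau-2\Ric^N(\tau).$$
Since $\Ric^N(\tau)=2|\tau|^2\tau-\bn|\tau|^2$, the function $F=D\tau=\dv_S\tau-2|\tau|^2$ satisfies $\bn F=2F\tau$. Hence the sign of $F$ is constant on almost every plaque. Applying \eqref{D0} to $Y=({\rm sign}\,F)\tau$, we get $\int|F|=0$. Then \eqref{Boch} with $Y=\tau$ gives $\int|\tau|^4=0$.

Thus $L$ is a Lipschitz section of the projectivized tangent bundle whose derivative is horizontal almost everywhere. This derivative agrees almost everywhere with a continuous field. Hence $L$ is of class $C^1$ and horizontal, i.e.\ it is parallel and therefore smooth. Note also that now $\E\pi=w=0$.

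\medskip
{\it Step 2: the curvature of $L$ is parallel along the leaves.} Let $\Omega=d\theta$, so that
\begin{equation}\label{Om}R(a,b,p,d)=\Omega(a,b)g(p,d).\end{equation}
The form $\Omega$ vanishes on the leaves, because $\theta=\beta$. Also $\Omega(p,a)=\Ric(a,p)=0$. Hence $\Omega=p^\flat\wedge v^\flat$ for a section $v$ of $S$, and $\nabla_p\Omega=\mathcal L_p\Omega=0$. For $y\in L^\perp$ we have $R(p,y)=0$ by \eqref{Om}. It follows that $\nabla_y\Omega$ is parallel along an orbit of $p$ whenever $y$ is. The second Bianchi identity and \eqref{Om} give
\begin{equation}\label{Bi}(\nabla_pR)(a,b,c,d)=(\nabla_c\Omega)(a,b)g(p,d)-(\nabla_d\Omega)(a,b)g(p,c).\end{equation}

On the open set $U=\{\Omega\neq0\}$ put $p_0=|v|p$, $q_0=q/|v|$ and $e=v/|v|$. Since $\nabla_p\Omega=0$, the set $U$ is invariant under the flow of $p$ and $\nabla_pp_0=0$. So $\dv p_0=0$. The function $|v|$ is bounded, hence $p_0$ is complete on $U$ and has the same orbits there as $p$.

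Let $\gamma(t)$ be an orbit of $p_0$. Let $\bar q$ and $\bar S$ be obtained from $q_0$ and $S$ at $\gamma(0)$ by parallel transport. Then
$$q_0=\bar q+z-\tfrac12|z|^2p_0,\qquad z(t)\in\bar S,\qquad\dot z\equiv\pi\mod L.$$
Apply Birkhoff's ergodic theorem to the horizontal lift of $p_0$ to $Q|_U$, which preserves a finite measure. Since $\E\pi=0$, we get $z(t)=o(t)$ for almost every initial point. By the Poincar\'e recurrence theorem we may also assume that $\gamma(t_k)\to\gamma(0)$ for some $t_k\to\infty$.

Let $x,y,y'$ be parallel sections of $\bar S$, and write $\tilde x=x-g(x,z)p_0\in S$. At the times $t_k$ the vectors $q_0,\tilde x,\tilde y,\tilde y'$ stay in a compact subset of $TM$. By \eqref{Om},
$$R(q_0,\tilde x,\tilde y,\tilde y')=R(\bar q,x,y,y')+R(z,x,y,y').$$
The first term on the right is constant by \eqref{Bi}. So the second is bounded at the times $t_k$, and $R(z,x,y,z)=O(|z|)$ at these times. Using \eqref{Om} and \eqref{Bi} again, we find
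\begin{align*}
R(q_0,\tilde x,\tilde y,q_0)&=R(\bar q+z,x,y,\bar q+z)+O(|z|)\\
&=t\,(\nabla_y\Omega)(\bar q,x)+R(z,x,y,z)+O(1+|z|),
\end{align*}
where $(\nabla_y\Omega)(\bar q,x)$ does not depend on $t$. The left hand side is bounded at the times $t_k$. Dividing by $t_k$ and passing to the limit, we obtain $(\nabla_y\Omega)(\bar q,x)=0$.

The form $\Omega$ is a section of the parallel bundle $L\wedge L^\perp$, so this means that $\nabla_y\Omega=0$. By continuity, $\nabla_y\Omega=0$ on the closure of $U$ for all $y\in L^\perp$. Outside this closure it is trivially true.

\medskip
{\it Step 3: $\Omega=0$.} By Step 2, $U$ is a union of leaves, and along them $\nabla p_0=0$ and $\bn e=0$. Therefore $\nabla p_0=Hp_0^\flat\otimes p_0$ for a smooth function $H$ on $U$. In particular $dp_0^\flat=0$, and computing the curvature of $L$ from the section $p_0$ gives
$$dH\wedge p_0^\flat=\Omega=p_0^\flat\wedge e^\flat.$$
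Thus $H$ is basic and $\bn H=-e$. Let $Y=(\arctan H)e$ on $U$ and $Y=0$ elsewhere. This field is tame and basic, so \eqref{D0} gives
$$0=\int DY=-\int_U\frac1{1+H^2}.$$
Hence $U$ is empty. $\Box$

\begin{theorem}\label{thHol} Let $(M,g)$ be a closed vacuum Einstein Lorentzian manifold. Its universal cover admits a parallel null vector field in each of the following cases:
\begin{description}
\item[(1)] the isometry group of $(M,g)$ is not compact;
\item[(2)] $M$ has a smooth foliation by null hypersurfaces whose null generators are complete geodesics;
\item[(3)] $M$ has a nowhere vanishing null Killing field; this field is then parallel.
\end{description}
If $(M,g)$ is locally indecomposable, then its holonomy algebra is either $\so(1,n+1)$ or an algebra $\h\zr\Real^n$ from Theorem \ref{thGal}.
\end{theorem}

{\bf Proof.} In each case we find a null geodesic foliation and apply Theorem \ref{thMain}.

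(1) By \cite[Theorem 1.2]{Z}, a divergent sequence of isometries of a closed Lorentzian manifold has a subsequence whose approximately stable vectors form a Lipschitz hyperplane field, tangent to a foliation with totally geodesic null leaves.

(2) Let $B$ be the shape operator of a leaf along an affinely parametrized generator. It is a symmetric operator on $L^\perp/L$. The Raychaudhuri equation gives $\frac d{dt}\tr B=-|B|^2\leq-\frac1n(\tr B)^2$ on the whole real line. This forces $\tr B=0$, and then $B=0$.

(3) A null Killing field $K$ satisfies $\nabla_KK=0$, so $\nabla K$ induces an operator $B$ on the Euclidean bundle $K^\perp/\Real K$. We have $0=\frac12\Box g(K,K)=g(\nabla K,\nabla K)=|B|^2$. Hence $K^\perp$ is integrable with totally geodesic leaves. By Theorem \ref{thMain}, $\nabla K^\flat=\alpha\otimes K^\flat$ for a 1-form $\alpha$. This tensor is skew-symmetric, so $\alpha=0$.

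The last claim follows from Theorem \ref{thGal} and the flatness of $L$. $\Box$

\section{Examples of closed vacuum Einstein manifolds}\label{secEx}

Consider a metric $g=h+G$ on $\Co\times\Real^4$. Here $h$ is a conformal metric on $\Co$, and $G=G(z)$ is a Lorentzian scalar product on $\Real^4$ that depends on $z=x+iy$ and has constant determinant. The standard reduction along commuting Killing fields (see e.g.\ \cite{Mai}) shows that $\Ric=0$ if and only if
\begin{equation}\label{KK}d*(G^{-1}dG)=0,\qquad\Ric^h=\tfrac14\tr(G^{-1}dG\otimes G^{-1}dG).\end{equation}
We solve this system by means of a holomorphic curve, as is done for the Riemannian metrics of \cite{GSVY}.

Let $\eta$ be the Lorentzian scalar product on $\Real^4$ whose only non-zero values on a basis $a_+,a_-,e_1,e_2$ are $\eta(a_\pm,a_\mp)=\eta(e_i,e_i)=1$. We extend it complex bilinearly and regard $X\otimes Y$ as the endomorphism $\eta(Y,\cdot)X$. For $|\ep|<1$ put
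$$c=\tfrac1{\sqrt2}(e_1+ie_2),\qquad k=e^za_++e^{-z}a_-,\qquad\nu=c+\ep k-\ep^2\bar c.$$
Then $\nu$ is holomorphic, $\eta(\nu,\nu)=0$, and $P=\eta(\nu,\bar\nu)=|1+\ep^2e^{2iy}|^2>0$. The real operator
$$s=2P^{-1}(\nu\otimes\bar\nu+\bar\nu\otimes\nu)-{\rm id}$$
equals $1$ on the positive definite plane spanned by ${\rm Re}\,\nu$ and ${\rm Im}\,\nu$, and $-1$ on its orthogonal complement. So $G=\eta(s\,\cdot,\cdot)$ is Lorentzian, has constant determinant, and satisfies $G^{-1}dG=s\,ds$. Define
$$g_\ep=P^2|dz|^2+G.$$

Let $\lambda=\frac12(3+\sqrt5)$, and define an isometry $B$ of $\eta$ by $Ba_\pm=\lambda^{\pm1}a_\pm$, $Be_i=e_i$. On the span of $a_\pm$ it is conjugate to $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, hence $B$ preserves a lattice $\Gamma\subset\Real^4$. We have $\nu(z+2\pi i)=\nu(z)$ and $\nu(z+\log\lambda)=B\nu(z)$. Therefore $g_\ep$ descends to the closed manifold $M$ obtained from $\Co\times\Real^4/\Gamma$ by the identifications
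$$(z,X)\sim(z+2\pi i,X)\sim(z+\log\lambda,BX).$$

\begin{theorem}\label{thEx} The metrics $g_\ep$ on $M$ are vacuum Einstein. The metric $g_0$ is flat, and for all sufficiently small $\ep\neq0$ the holonomy algebra of $g_\ep$ is $\so(1,5)$.
\end{theorem}

{\bf Proof.} Write $\p=\p_z$. The vector $m=\p\nu-(\p\log P)\nu$ is $\eta$-orthogonal to $\nu$ and $\bar\nu$, and $\eta(m,\bar m)=P\,\p\bar\p\log P$. We have $\p s=2P^{-1}(m\otimes\bar\nu+\bar\nu\otimes m)$, so
$$s\,\p s=2P^{-1}(\bar\nu\otimes m-m\otimes\bar\nu)=2\p K,\qquad K=P^{-1}(\bar\nu\otimes\nu-\nu\otimes\bar\nu).$$
Since $\bar K=-K$, we get $\bar\p(s\,\p s)+\p(s\,\bar\p s)=0$. This is the first equation of \eqref{KK}. Next,
$$\tr(s\,\p s\,s\,\p s)=0,\qquad\tr(s\,\p s\,s\,\bar\p s)=-8P^{-1}\eta(m,\bar m)=-8\,\p\bar\p\log P.$$
For $h=P^2|dz|^2$ we have $\Ric^h(\p,\p)=0$ and $\Ric^h(\p,\bar\p)=-2\,\p\bar\p\log P$. This gives the second equation.

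The metric $g_0$ has constant coefficients, and
$$g_\ep=g_0+\ep(\Phi+\bar\Phi)+O(\ep^2),\qquad\Phi(X,Y)=2\eta(k,X)\eta(\bar c,Y)+2\eta(\bar c,X)\eta(k,Y).$$
Let $\dot R$ be the derivative of the curvature at $\ep=0$. We identify skew-symmetric operators with bivectors using $g_0$. Since $\p^2\Phi=\Phi$ and $\bar\p\Phi=0$, for $X\in\Co^4$ the operator $\dot R(\p,X)$ is a fixed non-zero multiple of
$$\bar\p\wedge\big(\eta(k,X)\bar c-\eta(\bar c,X)k\big).$$
Take $X=c$ at two suitable points, and $X=a_-$. Together with their conjugates, these finitely many values of $\dot R$ span a space containing $\p_x\wedge a_\pm$, $\p_y\wedge a_\pm$, $\bar\p\wedge\bar c$ and $\p\wedge c$. The first four generate $\so(V)$, where $V$ is the complex span of $\p_x,\p_y,a_+,a_-$. Their brackets with the last two give $V\wedge c$ and $V\wedge\bar c$. So these elements generate $\so(6,\Co)$.

Transport the corresponding values of $\ep^{-1}R$ to a base point along fixed paths. The results belong to the complexified holonomy algebra of $g_\ep$, and they converge to the above values of $\dot R$ as $\ep\to0$. Linear independence of finitely many iterated brackets is an open condition. Hence the holonomy algebra has dimension 15 for small $\ep\neq0$. $\Box$

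\medskip
{\bf Remark.} The metric $g_0$ has the parallel null lines $\Real a_\pm$, but no finite cover has a parallel null vector field. So the word ``locally'' cannot be omitted from Theorem \ref{thMain}. The isometry group of $g_0$ is non-compact, as it contains the map $(z,X)\mapsto(z,BX)$. By Theorems \ref{thMain} and \ref{thHol}, for small $\ep\neq0$ the metric $g_\ep$ has no null geodesic foliation and its isometry group is compact.

\section{Closed totally Ricci-isotropic manifolds}\label{secIso}

Following \cite{Gal}, we say that $(M,g)$ is {\it totally Ricci-isotropic} if $g$ vanishes on the image of the Ricci operator. This class contains the vacuum Einstein manifolds, the pure radiation spacetimes and the manifolds with a parallel spinor.

\begin{theorem} If $L^\perp$ is a null geodesic foliation on a closed totally Ricci-isotropic Lorentzian manifold, then $L$ is locally spanned by a parallel vector field. In particular, no closed totally Ricci-isotropic Lorentzian manifold has a holonomy algebra of type 1.
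\end{theorem}

{\bf Proof.} At each point $\Ric=\pm k^\flat\otimes k^\flat$, where $k$ is null or zero. Formula \eqref{Ricxy} was derived without any curvature assumption, and it gives $\Ric(p,p)=0$. Hence $g(k,p)=0$, i.e.\ $k\in L$. This is condition \eqref{R}, the only part of the Einstein equation used in the proof of Theorem \ref{thMain}. $\Box$

\end{document}
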